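\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Jac}{\mathcal{J}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\re}{\operatorname{Re}}
\begin{document}
\title[Partial Hessian Estimates]{Hessian estimates outside sets of codimension one for special Lagrangian equations with subcritical phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the Hessian of smooth solutions to the special Lagrangian equation, for every phase and dimension, outside a set of arbitrarily small $(n-1+\delta)$-dimensional content. The bound depends on the solution only through a H\"older norm. Limits of smooth solutions are analytic outside a closed $(n-1)$-rectifiable set, and are $C^1$ outside a closed set of codimension two. The dimension $n-1$ is optimal at every subcritical phase. In dimension three, entire solutions of any phase with linear gradient growth are quadratic.
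\end{abstract}
\maketitle

\section{Introduction}

In this paper, we determine the dimension of the set on which the interior Hessian estimate can fail for smooth solutions of the special Lagrangian equation
\begin{equation}\label{sl}
F(D^2u)=\sum_{i=1}^n\arctan\lambda_i=\Theta .
\end{equation}
Here $n\ge3$, the $\lambda_i$ are the eigenvalues of $D^2u$, and the phase $\Theta$ is an arbitrary constant.

By Harvey--Lawson [HL], equation \eqref{sl} makes the gradient graph $L=\{(x,Du(x))\}\subset\R^n\times\R^n$ calibrated, and hence area-minimizing. For critical and supercritical phases $|\Theta|\ge(n-2)\pi/2$, the level set of $F$ is convex [Y2], and Wang--Yuan [WdY2] bounded the Hessian at every interior point in terms of the gradient. For subcritical phases $|\Theta|<(n-2)\pi/2$, they showed that no such bound exists [WdY1].

Our main result is the substitute that holds for all phases. Below, $[u]_{\alpha,B}$ is the H\"older seminorm on $B$, and $\Hh^s_\infty(E)$ is the infimum of $\sum r_i^s$ over covers of $E$ by balls of radii $r_i$.

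\begin{theorem}\label{t1}
Given $0<\alpha\le1$ and $H,\delta>0$, there is $C=C(n,\alpha,H,\delta)>2$ such that every smooth solution to \eqref{sl} on $B_1\subset\R^n$, of any phase, with $[u]_{\alpha,B_1}\le H$ satisfies
\begin{align}
\Hh_\infty^{n-1+\delta}\big(\{x\in B_{1/2}:|D^2u(x)|>C\}\big)&<\delta,\label{e1}\\
\Hh_\infty^{n-2+\delta}\big(\{x\in B_{1/2}:\osc_{B_{1/C}(x)}Du>\delta\}\big)&<\delta.\label{e2}
\end{align}
\end{theorem}

These estimates follow from a description of the limits of smooth solutions.

\begin{theorem}\label{t2}
Let $u_j$ be smooth solutions to \eqref{sl} on $B_1$ with phases $\Theta_j\to\Theta$, bounded in $C^{0,\alpha}(B_1)$ for some $0<\alpha\le1$. Then a subsequence converges uniformly to a locally Lipschitz function $u$, and there are relatively closed sets $S'\subset S\subset B_1$ with the following properties.
\begin{enumerate}
\item[(i)] $S$ is covered by countably many Lipschitz images of $\R^{n-1}$ and a set of zero $\Hh^{n-1}$ measure. Outside $S$, the function $u$ is an analytic solution to \eqref{sl}, and the convergence is smooth.
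\item[(ii)] $\dim_{\Hh}S'\le n-2$. Outside $S'$, the gradient $Du$ is locally H\"older continuous, its graph is an analytic submanifold, and $Du_j\to Du$ locally uniformly.
\item[(iii)] $u_j\to u$ strongly in $W^{2,1}_{loc}(B_1)$. The graph of $Du$ over $B_1\setminus S$ is an area-minimizing current without boundary in $B_1\times\R^n$.
\item[(iv)] If $u\in C^{1,\beta}_{loc}(B_1)$ for some $\beta>1/3$, then $S=S'$.
\end{enumerate}
\end{theorem}

The dimension $n-1$ in (i) and the exponent $1/3$ in (iv) are both optimal.

\begin{theorem}\label{t3}
Let $|\Theta|<(n-2)\pi/2$, and let $\Sigma\subset\R^n$ be a smooth minimal hypersurface through $0$ whose second fundamental form is nonzero at $0$. On some ball $B_r$ there are smooth solutions $u^\varepsilon$ to \eqref{sl}, $\varepsilon>0$ small, with uniformly bounded gradients and
\[
|D^2u^\varepsilon|\ge c/\varepsilon\quad\text{on }\Sigma\cap B_r .
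\]
As $\varepsilon\to0$, they converge to a $C^{1,1/3}$ function whose gradient graph is analytic and whose singular set is $\Sigma\cap B_r$.
\end{theorem}

Thus \eqref{e1} is false with $n-1$ in place of $n-1+\delta$. It is also false with $\osc u$ in place of the H\"older seminorm. Indeed, Fan--Li--Wang [FLW] found uniformly bounded solutions of helicoid type whose Hessians tend to infinity almost everywhere.

One application is a Liouville theorem in dimension three that needs no condition on the phase or on the Hessian.

\begin{theorem}\label{t4}
Let $n=3$.
\begin{enumerate}
\item[(a)] Let $u$ be a smooth solution to \eqref{sl} on $\R^3$ with
\[
\liminf_{R\to\infty}R^{\alpha-2}[u]_{\alpha,B_R}<\infty
\]
for some $0<\alpha\le1$; for instance, $|Du|\le K(1+|x|)$. Then $u$ is a quadratic polynomial.
\item[(b)] In Theorem \ref{t2}, $x_0\in S$ if and only if $r^{-1}\osc_{B_r(x_0)\setminus S}Du\to\infty$ as $r\to0$.
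\end{enumerate}
\end{theorem}

The entire solutions in [FLW] are nonquadratic and have quadratic growth, so (a) fails for $\alpha=0$. The conclusion of (a) was known for bounded Hessians (see [FC], [HNY]), under a small growth constant together with an eigenvalue constraint [WY1], and for critical and supercritical phases [WY2], [Y2].

The first singular solutions to \eqref{sl} are due to Nadirashvili--Vl\u{a}du\c{t} [NV] and Wang--Yuan [WdY1]. They have isolated singular points in $\R^3$, where a smooth gradient graph has a vertical tangent. Part (ii) of Theorem \ref{t2} says that, outside codimension two, every singularity of a limit of smooth solutions arises from a vertical tangent in this way. Mooney--Savin [MS] later built a viscosity solution whose gradient jumps across a surface and whose gradient graph is not minimal. By (ii), it is not a limit of smooth solutions bounded in any H\"older norm.

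Among positive results at subcritical phases, Fan [F] proved minimality of the gradient graph for semi-convex solutions in suitable Sobolev classes. In dimension three he also showed that semi-convex solutions in $W^{2,1}\cap C^{1,\beta}$, $\beta>1/3$, are smooth. Li--Wei [LW] obtained a gradient estimate for small heights in dimension three. Bhattacharya--Orriols--Skorobogatova [BOS] proved that $C^{1,1}$ solutions are smooth outside codimension five, and gave a singular example in $\R^5$. Our theorems assume no bound on the Hessian, not even from one side.

We point out what is not achieved. Theorem \ref{t2} concerns limits of smooth solutions, and not all viscosity solutions. We also do not show that $S'$ is empty when $n=3,4$. So (iv) is only a partial result toward the conjecture of [WdY1] that $C^{1,\beta}$ solutions with $\beta>1/3$ are smooth, which fails for $n\ge5$ by [BOS]. The constant in Theorem \ref{t1} comes from compactness and is not explicit.

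The proof has three parts. First we bound the volume of $L$. As in [WdY2], we use the divergence structure of the elementary symmetric functions $\sigma_k(D^2u)$. The positivity of $\sigma_k$ used there is lost at subcritical phases. We replace it by an interpolation inequality, built on the double divergence form of Hessian minors (cf.\ [BJ]). The gradient graphs then converge to an area-minimizing current.

Next we show that this current has no vertical part. A vertical Lagrangian piece is ruled by affine subspaces. By Almgren's theorem and analytic continuation the rulings are complete, which contradicts the gradient bound.

Finally we show that no vertical fiber in the regular part contains more than one point. Such a fiber is contractible, because it is approximated by graphs. It is also a compact analytic set, and so it carries a nontrivial cycle modulo two unless it is finite.

\textbf{Notation.} Points of $\mathbb C^n=\R^n\times\R^n$ are $z=(x,y)$, and $\pi(x,y)=x$. We write $dz=dz_1\wedge\cdots\wedge dz_n$ and $dx=dx_1\wedge\cdots\wedge dx_n$. Balls $B_r$ lie in $\R^n$. The relation $f\asymp g$ means that $f/g$ lies between two positive constants.

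\section{Preliminary inequalities}

For a smooth function $u$ on $B_1$, put
\[
V=\sqrt{\det\big(I+(D^2u)^2\big)},\qquad m(r)=\int_{B_r}V\,dx .
\]
By the Cauchy--Binet formula, $V^2$ is the sum of the squares of all minors of $D^2u$. Hence $|M|\le V$ for every minor $M$. If $u$ solves \eqref{sl}, then $\det(I+\sqrt{-1}D^2u)=e^{\sqrt{-1}\Theta}V$, so that
\begin{equation}\label{cal}
V=\sum_{k=0}^n\cos\Big(\frac{k\pi}{2}-\Theta\Big)\sigma_k(D^2u).
\end{equation}

The first lemma does not use the equation. Let $a_k(r)$ be the supremum of $|\int\varphi M\,dx|$ over all minors $M$ of order $k$ and all $\varphi\in C_0^\infty(B_r)$ with $\|\varphi\|_{C^{2,\alpha}}\le1$.

\begin{lemma}\label{l1}
Suppose $\|u\|_{C^{0,\alpha}(B_1)}\le H$ with $H\ge1$, and set $N=2+2/\alpha$. There is $C_0=C_0(n)\ge1$ such that for $0\le k\le n$, $0<s<1$ and $r+ks<1$,
\begin{equation}\label{interp}
a_k(r)\le s\,m(r+ks)+|B_1|\Big(\frac{2C_0H}{s}\Big)^{N^k-1}.
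\end{equation}
\end{lemma}

\begin{proof}
Step 1. Let $M=\det(u_{ij})_{i\in I,\,j\in J}$ with $|I|=|J|=k\ge1$. The cofactors $C^{ij}$ of this submatrix are, up to sign, minors of order $k-1$. Apply the Piola identity to $(u_i)_{i\in I}$ in the variables $x_J$, and to $(u_j)_{j\in J}$ in the variables $x_I$. We get $\sum_j\partial_jC^{ij}=0$ and $\sum_i\partial_iC^{ij}=0$. Therefore $kM=\sum\partial_{ij}(uC^{ij})$, and
\[
k\int\varphi M\,dx=\sum_{i\in I,\,j\in J}\int u\varphi_{ij}\,C^{ij}\,dx .
\]

The function $\psi=u\varphi_{ij}$ satisfies $\|\psi\|_{C^{0,\alpha}(\R^n)}\le C(n)H$. Its mollification $\psi_\rho$ at scale $\rho<1-r$ is supported in $B_{r+\rho}$, and
\[
|\psi-\psi_\rho|\le C(n)H\rho^\alpha,\qquad\|\psi_\rho\|_{C^{2,\alpha}}\le C(n)H\rho^{-2}.
\]
Writing $\psi=(\psi-\psi_\rho)+\psi_\rho$ and using $|C^{ij}|\le V$, we obtain
\begin{equation}\label{rec}
a_k(r)\le C_0H\big[\rho^\alpha m(r+\rho)+\rho^{-2}a_{k-1}(r+\rho)\big].
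\end{equation}

Step 2. We use induction on $k$. The case $k=0$ is clear. Put
\[
Q=2C_0H/s,\qquad\rho=Q^{-1/\alpha},\qquad s'=\rho^{2+\alpha}.
\]
Then $s'\le\rho\le s$, and
\[
C_0H\rho^\alpha=C_0H\rho^{-2}s'=\frac s2,\qquad C_0H\rho^{-2}\le Q^{N-1},\qquad\frac{2C_0H}{s'}\le Q^N .
\]
Insert \eqref{interp} for $k-1$, with parameter $s'$, into \eqref{rec}. The terms containing $m$ add up to at most $s\,m(r+ks)$. The remaining term is at most $|B_1|Q^{N-1}Q^{N(N^{k-1}-1)}=|B_1|Q^{N^k-1}$.
\end{proof}

\begin{proposition}\label{p1}
Let $u$ be a smooth solution to \eqref{sl} on $B_1$ with $[u]_{\alpha,B_1}\le H$. Then for each $r<1$,
\[
\int_{B_r}V\,dx+\sup_{B_r}|Du|\le C(n,\alpha,H,r).
\]
\end{proposition}

\begin{proof}
After subtracting a constant and enlarging $H$, we may apply Lemma \ref{l1}. Take a cut-off function $\eta\in C_0^\infty(B_{r+d})$, with $\eta\ge0$, $\eta=1$ on $B_r$ and $\|\eta\|_{C^{2,\alpha}}\le C(n)d^{-3}$. Multiply \eqref{cal} by $\eta$ and integrate. This gives
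\[
m(r)\le C_1d^{-3}\Big[s\,m(r+d+ns)+(2C_0H/s)^{N^n-1}\Big]
\]
with $C_1=C_1(n)\ge1$. Choosing $s=d^3/(2nC_1)$, we get
\[
m(r)\le\tfrac12m(r+2d)+C(n,\alpha)H^{N^n}d^{-3N^n}\qquad\text{whenever }r+2d<1 .
\]
Iterate this with $d_i=\frac14(1-r)(1-\tau)\tau^i$, where $\tau^{3N^n}=3/4$. The radii stay below $(1+r)/2$, where $m$ is finite, and the error terms form a convergent geometric series. The volume bound follows.

For the gradient, let $\overline{B_{2\rho}(x_0)}\subset B_1$ and $\ell=\osc_{B_\rho(x_0)}Du$. The graph over $B_\rho(x_0)$ is connected, so it contains at least $\ell/(2\rho)$ points at mutual distances at least $2\rho$. By the monotonicity formula, the ball of radius $\rho$ in $\R^{2n}$ about each of these points contains volume at least $|B_\rho|$ of $L$. Hence
\[
\frac{\ell}{2\rho}|B_\rho|\le\int_{B_{2\rho}(x_0)}V\,dx .
\]
The average of $Du$ over $B_\rho(x_0)$ has size at most $n\rho^{-1}\osc u$. This completes the proof.
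\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}

We use the following known facts. In (F1)--(F3), the currents are $n$-dimensional, locally integral, area-minimizing and without boundary in an open subset of $\R^{2n}$.
\begin{enumerate}
\item[(F1)] A sequence $T_j$ with locally bounded masses subconverges to such a current $T$. The measures $\|T_j\|$ converge to $\|T\|$, and the supports converge locally in the Hausdorff sense [S].
\item[(F2)] Outside a relatively closed set $\Sing T$ of Hausdorff dimension at most $n-2$, the support of $T$ is a smooth embedded minimal submanifold $\Reg T$, with locally constant multiplicity [Al], [DS]. This submanifold is real analytic.
\item[(F3)] Near a point where $T$ has density one, $T$ is regular, and the $T_j$ in (F1) are single smooth graphs converging smoothly to $T$ [A].
\item[(F4)] A compact real analytic subset $K$ of a real analytic manifold is a neighborhood retract [Lo]. If $\dim K=d$, then $H_d(K;\mathbb Z_2)\ne0$ [BH].
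\end{enumerate}

Let $D\subset\R^n$ be open, and let $T$ be a locally integral $n$-current without boundary in $D\times\R^n$. Write $\Jac=\langle\vec T,dx\rangle$ for the Jacobian of $\pi$ along $T$. We call $T$ \emph{graphical} if:
\begin{itemize}
\item it is calibrated by $\re(e^{-\sqrt{-1}\Theta}dz)$ for some $\Theta$;
\item $\pi$ is proper on $\spt T$;
\item $\Jac\ge0$ almost everywhere, and $\pi_\#T=[\![D]\!]$.
\end{itemize}
Such a current is area-minimizing, and its tangent planes are Lagrangian [HL]. The gradient graph of a smooth solution is graphical. By (F1), a limit of graphical currents is graphical, provided that the masses and supports are uniformly bounded over compact subsets of $D$.

\begin{proposition}\label{p2}
Let $T$ be graphical. Put
\[
Z=\Reg T\cap\{\Jac=0\},\qquad G=\Reg T\setminus Z,\qquad\Omega=\pi(G).
\]
Then $Z$ is covered by countably many analytic submanifolds of dimension $n-1$. The set $G$ is dense in $\spt T$, and $T$ is the current of integration over $G$ with multiplicity one. Moreover $\Omega$ is open, $\pi:G\to\Omega$ is an analytic diffeomorphism, and
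\[
\spt T\cap\pi^{-1}(\Omega)=G,\qquad D\setminus\Omega=\pi(Z\cup\Sing T).
\]
\end{proposition}

\begin{proof}
Step 1. We show that $\Jac$ does not vanish on any nonempty open set $O\subset\Reg T$. Suppose it does. After shrinking $O$, we may assume that $d\pi$ has constant rank $l<n$ on $O$. By the rank theorem, we may also assume that $X=\pi(O)$ is a connected analytic $l$-dimensional submanifold, that the fibers of $O\to X$ are connected, and that there is an analytic section $x\mapsto(x,\xi(x))$.

A vector tangent to a fiber has the form $(0,v)$. Since $O$ is Lagrangian, $v\perp T_xX$. Thus $O$ is an open subset of the connected analytic $n$-manifold
\[
\mathcal N=\{(x,\xi(x)+v):x\in X,\ v\perp T_xX\}.
\]
The closed set $\Sing T$ has zero $\Hh^{n-1}$ measure, so $\mathcal N'=\mathcal N\setminus\Sing T$ is connected and dense in $\mathcal N$.

Let $E$ be the set of points of $\mathcal N'$ having a neighborhood in $\mathcal N$ that lies in $\spt T$. It is open and nonempty. Suppose $z\in\mathcal N'$ is a limit of points of $E$. Then $z\in\Reg T$, so near $z$ the set $\spt T$ is the zero set of an analytic map. This map vanishes on a nonempty open part of a connected neighborhood of $z$ in $\mathcal N$, and hence on all of it. So $z\in E$.

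It follows that $E=\mathcal N'$ and $\mathcal N\subset\spt T$. But the fibers of $\mathcal N$ are affine spaces of dimension $n-l\ge1$, while $\pi$ is proper on $\spt T$. This is a contradiction.

Step 2. By Step 1, the analytic function $\Jac$ vanishes to finite order at each point of $Z$. In local analytic coordinates, $Z$ is therefore covered by the hypersurfaces $\{\partial^\gamma\Jac=0,\ \nabla\partial^\gamma\Jac\ne0\}$. In particular $Z\cup\Sing T$ is $\|T\|$-null, and $G$ is dense in $\spt T$.

On $G$, the map $\pi$ is an orientation preserving local diffeomorphism, so $\Omega$ is open. Since $\pi_\#T=[\![D]\!]$, the multiplicities of $T$ at the points of $G\cap\pi^{-1}(x)$ add up to one for almost every $x$. Hence the multiplicity is one and $\pi$ is injective on $G$.

Thus $G$ is the graph of an analytic map on $\Omega$, and it is relatively closed in $\Omega\times\R^n$. By density, $\spt T$ has no other points over $\Omega$. Finally, $\pi(\spt T)$ is relatively closed and has full measure, so it equals $D$.
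\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Step 1. By Proposition \ref{p1} and (F1), we may assume that $u_j\to u$ uniformly, that $u$ is locally Lipschitz, and that the gradient graphs $L_j$ converge to a graphical current $T$. With the notation of Proposition \ref{p2}, set
\[
S=B_1\setminus\Omega,\qquad S'=\pi(\Sing T).
\]
These sets are relatively closed, $S=S'\cup\pi(Z)$, and $\dim_{\Hh}S'\le n-2$.

Since $T$ has multiplicity one, (F3) shows that $L_j$ converges smoothly near $\Reg T$. Over $\Omega$, the support of $T$ is the analytic graph $G$, which has no vertical tangents. Hence $u_j\to u$ smoothly on $\Omega$, and $G$ is the graph of $Du$. This proves (i) and the second statement in (iii).

Step 2. Let $V_j$ and $V$ be the volume elements of $u_j$ and of $u|_\Omega$. Because $\|T_j\|\to\|T\|$ and $\|T\|$ is carried by $G$,
\[
\int\varphi V_j\,dx\to\int_\Omega\varphi V\,dx\qquad\text{for all }\varphi\in C_0(B_1).
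\]
Also $V_j\to V$ almost everywhere. By Scheff\'e's lemma, $V_j\to V$ in $L^1_{loc}$. Since $|D^2u_j|\le V_j$, the Hessians converge in $L^1_{loc}$ as well. This proves (iii).

Step 3. Fix $x\notin S'$. The fiber $K=\spt T\cap\pi^{-1}(x)$ is a nonempty compact analytic subset of $\Reg T$. We claim that it is a single point.

By (F4), there is a neighborhood $O$ of $K$ in $\Reg T$ that retracts onto $K$. Choose $r$ so small that $\spt T\cap\pi^{-1}(\overline{B_{2r}(x)})\subset O$. The set $W_j=L_j\cap\pi^{-1}(B_r(x))$ is homeomorphic to a ball. For large $j$, the nearest point projection $P$ onto $\spt T$ is continuous on $W_j$ and maps it into $O$. By smooth convergence near $K$, there is a continuous map $s_j:K\to W_j$ with $P\circ s_j=\mathrm{id}$.

Composing with the retraction, we see that the identity map of $K$ factors through $W_j$. So $K$ is contractible. By (F4), $\dim K=0$, and the claim follows.

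Consequently, over $B_1\setminus S'$ the analytic manifold $\spt T$ is the graph of a continuous map. The Hausdorff convergence of supports shows that $Du_j$ converges locally uniformly to this map, which is therefore $Du$. On a small compact coordinate ball in $\spt T$, the function $|x-\tilde x|$ of two points $(x,y)$, $(\tilde x,\tilde y)$ vanishes only where $|y-\tilde y|$ does. The \L ojasiewicz inequality [BM, Theorem 6.4] gives $|y-\tilde y|\le C|x-\tilde x|^{\beta}$ there, for some $\beta>0$. This proves (ii).

Step 4. Suppose $u\in C^{1,\beta}_{loc}$ with $1/3<\beta\le1$. Then $\spt T$ is the graph of $Du$, and $\pi$ is injective on it. We show that $Z$ is empty.

Suppose $z\in Z$. Choose Euclidean coordinates centered at $\pi(z)$, and analytic coordinates $(\xi,\eta)\in\R^k\times\R^{n-k}$ on $\Reg T$ centered at $z$, such that
\[
\pi(\xi,\eta)=(g(\xi,\eta),\eta),\qquad Dg(0)=0,\qquad k\ge1 .
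\]
The map $g_0=g(\cdot,0)$ is injective, so its local degree is $\pm1$. The H\"older bound gives $|g_0(\xi)|\ge c|\xi|^{1/\beta}$ with $1/\beta<3$. Hence the quadratic Taylor polynomial $q$ of $g_0$ has no zero other than the origin, and $g_0$ has the same local degree as $q$. But $q(-\xi)=q(\xi)$, so this degree is even. This contradiction proves (iv).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose that \eqref{e1} fails with $C=j$ for solutions $u_j$. Normalize $u_j(0)=0$ and pass to a subsequence as in Theorem \ref{t2}. Cover $S\cap\overline{B_{1/2}}$ by open balls with $\sum r_i^{n-1+\delta}<\delta$. The rest of $\overline{B_{1/2}}$ is a compact subset of $B_1\setminus S$, on which $D^2u_j$ is bounded by (i). This is a contradiction.

The same argument, with $S'$ and (ii), gives \eqref{e2}. Both exceptional sets decrease as $C$ grows, so one constant serves for both estimates.
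\end{proof}

\section{Proof of Theorem \ref{t3}}

As in [NV] and [WdY1], we solve a Cauchy problem in coordinates in which the gradient graph is not vertical. Our model is the conormal bundle of $\Sigma$ (cf.\ [HL]), sheared by $(x,y)\mapsto(x,y+bx)$.

Replacing $u$ by $-u$ if necessary, we assume $\Theta<\pi/2$. Then
\[
\Theta=\frac\pi2+(n-1)\gamma,\qquad-\frac\pi2<\gamma<0 .
\]
Put $b=\tan\gamma<0$. Write $\Sigma$ near $0$ as $\{x_n=h(x')\}$, with $h$ analytic, $h(0)=0$ and $Dh(0)=0$. Denote its second fundamental form by $II$.

Step 1. Let $B$ be a small symmetric matrix of size $n-1$, and let $q\in\R^{n-1}$ and $\mu>0$ be small. Set
\[
A=bI+(B\oplus0)+\mu^{-1}\nu\otimes\nu,\qquad\nu=(q,1).
\]
The expression $\mu\det(I+\sqrt{-1}A)$ is a polynomial in $(\mu,B,q)$. At $B=0$, $q=0$, it equals
\[
(1+\sqrt{-1}b)^{n-1}\big(\mu+\sqrt{-1}(1+b\mu)\big).
\]
Its argument $F(A)$ therefore extends to an analytic function $\Phi(\mu,B,q)$ near the origin, with $\Phi(0)=\Theta$ and $\partial_\mu\Phi(0)=-1$. Letting $\mu\to0^+$, we find
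\begin{equation}\label{phi0}
\Phi(0,B,q)=\frac\pi2+\sum_{i=1}^{n-1}\arctan(b+\kappa_i),
\end{equation}
where the $\kappa_i$ are the eigenvalues of the quadratic form $B\oplus0$ restricted to $\nu^\perp$. By the implicit function theorem, $\Phi=\Theta$ is equivalent to
\begin{equation}\label{M}
\mu=\mathcal M(B,q)=P(B,q)\big[\Phi(0,B,q)-\Theta\big],
\end{equation}
where $P$ is analytic and $P(0,0)=1$.

Step 2. The Cauchy--Kovalevskaya theorem gives a solution $w=w^\varepsilon(x',t)$, analytic in $(x',t,\varepsilon)$ near the origin, of
\[
w_{tt}=-\mathcal M(D^2_{x'}w,D_{x'}w_t),\qquad w(x',0)=\frac\varepsilon2|x'|^2,\qquad w_t(x',0)=-h(x').
\]
Put $\mu^\varepsilon=-w^\varepsilon_{tt}$.

Since $\mathcal M(0,q)=0$, we have $w^0=-th+O(t^3)$. Thus for $\varepsilon=0$,
\[
B=-tD^2h+O(t^3),\qquad\nu=(-Dh,1)+O(t^2).
\]
Up to errors $O(t^3)$, the $\kappa_i$ are the eigenvalues of $-t\sqrt{1+|Dh|^2}\,II$. These sum to zero, because $\Sigma$ is minimal. Expanding \eqref{phi0} to second order and using \eqref{M}, we get
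\[
\mu^0=P\,\frac{-b}{(1+b^2)^2}\,(1+|Dh|^2)\,|II|^2\,t^2+O(t^3)\asymp t^2 .
\]

Also $\mu^\varepsilon(0,0)=\mathcal M(\varepsilon I,0)$, so $\partial_\varepsilon\mu^\varepsilon=(n-1)/(1+b^2)>0$ at $(x',t,\varepsilon)=0$. Hence on a fixed small cylinder, and for all small $\varepsilon\ge0$,
\begin{equation}\label{mu}
\mu^\varepsilon\asymp t^2+\varepsilon .
\end{equation}

Step 3. By \eqref{mu}, $x_n=-w_t(x',t)$ is strictly increasing in $t$, and it equals $h(x')$ at $t=0$. So $(x',t)\mapsto(x',x_n)$ is a homeomorphism whose image contains a ball $B_r$ independent of $\varepsilon$. It is an analytic diffeomorphism where $\mu^\varepsilon>0$. Define
\[
u^\varepsilon(x)=\frac b2|x|^2+w(x',t)+tx_n .
\]
Then $Du^\varepsilon=bx+(D_{x'}w,t)$, which is uniformly bounded.

Where $\mu^\varepsilon>0$, we have $dt=\nu\cdot dx/\mu^\varepsilon$ with $\nu=(D_{x'}w_t,1)$. It follows that $D^2u^\varepsilon$ is the matrix $A$ of Step 1, with $B=D^2_{x'}w$, $q=D_{x'}w_t$ and $\mu=\mu^\varepsilon$. Thus $u^\varepsilon$ solves \eqref{sl} there, and
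\[
|D^2u^\varepsilon|\asymp(t^2+\varepsilon)^{-1}.
\]
For $\varepsilon>0$, the solution is smooth on $B_r$, and $|D^2u^\varepsilon|\asymp1/\varepsilon$ on $\Sigma$.

For $\varepsilon=0$, we have $|x_n-h(x')|\asymp|t|^3$. So $u^0$ is $C^1$, it is analytic off $\Sigma$, and $|D^2u^0|\asymp\operatorname{dist}(x,\Sigma)^{-2/3}$. Therefore $u^0\in C^{1,1/3}$, with singular set $\Sigma\cap B_r$. Its gradient graph is analytically embedded by the parameters $(x',t)$. Clearly $u^\varepsilon\to u^0$ uniformly. The proof of Theorem \ref{t3} is complete.

\section{Proof of Theorem \ref{t4}}

We use the theorem of Bellettini--Rivi\`ere [BR]: the link in $S^5$ of a special Lagrangian integral cone in $\mathbb C^3$ is smooth outside finitely many points.

\begin{proposition}\label{p3}
A graphical current $T$ over $\R^3$ which is a cone is a non-vertical plane of multiplicity one.
\end{proposition}

\begin{proof}
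Let $\Lambda$ be the regular part of the link. It is an analytic minimal Legendrian surface in $S^5$. Since $\pi$ is proper on the cone, $x\ne0$ on the link. So $p=x/|x|$ maps $\Lambda$ into $S^2$. By Proposition \ref{p2}, the Jacobian of $p$ is nonnegative for a suitable orientation, it is positive on a dense set, and $p$ is injective on that set.

Step 1. We show that $p$ is a local diffeomorphism, by an argument of Lewy [Le]. Suppose $dp$ is singular at $z$, and rotate so that $p(z)=(0,0,1)$.

Every nonzero linear combination $f$ of $x_1$ and $x_2$ satisfies $f(z)=0$ and $\triangle_\Lambda f=-2f$. It does not vanish identically near $z$. So in a conformal coordinate $\zeta$ centered at $z$, its leading Taylor polynomial is harmonic. Choose two such combinations $f_1,f_2$ with linearly independent leading terms
\[
\re(c_1\zeta^j),\qquad\re(c_2\zeta^k),\qquad1\le j\le k .
\]
The map $(f_1/x_3,f_2/x_3)$ represents $p$ in a chart, so $k\ge2$.

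If $j<k$, the leading term of the Jacobian is a nonzero multiple of $|\zeta|^{2j-2}\operatorname{Im}(\bar c_1c_2\zeta^{k-j})$, which changes sign. If $j=k$, the local degree is $\pm k$, so nearby regular values have at least two preimages. Both cases are impossible.

Step 2. Hence $p$ is a diffeomorphism from $\Lambda$ onto an open subset of $S^2$. The whole link projects onto $S^2$, so by [BR] this open set has finite complement.

By the monotonicity formula, the area of $\Lambda$ in a ball of radius $r$ is at most $Cr^2$. A logarithmic cut-off at the singular points then shows that the ends of $\Lambda$ have zero capacity. So $\Lambda$ is conformally a sphere with finitely many punctures. The inclusion $\Psi:\Lambda\to S^5$ is a harmonic map of finite energy, and it extends smoothly across the punctures [SU].

The cubic form $\langle\Psi_{\zeta\zeta},J\Psi_\zeta\rangle\,d\zeta^3$ of a minimal Legendrian surface is holomorphic and determines the second fundamental form (cf.\ [Ya]). Here $J$ is the complex structure of $\mathbb C^3$. On a sphere this form vanishes. Thus $\Lambda$ is totally geodesic, and $T$ is a plane. By Proposition \ref{p2}, the plane is non-vertical and has multiplicity one.
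\end{proof}

\begin{proof}[Proof of Theorem \ref{t4}]
(a) Subtracting an affine function, we assume $u(0)=0$ and $Du(0)=0$. For a sequence $R_j\to\infty$, the solutions $u(R_jx)/R_j^2$ are bounded in $C^{0,\alpha}(B_1)$. By Proposition \ref{p1} and the monotonicity formula, $L$ has finite density $\theta$ at infinity. A subsequence of $L/R_j$ therefore converges to a cone $T$ of density $\theta$.

By Proposition \ref{p1} again, $T$ is graphical over $B_1$, and hence over $\R^3$ by scaling. Proposition \ref{p3} gives $\theta=1$. Then $L$ is a plane, by the monotonicity formula, and $u$ is quadratic.

(b) If $x_0\notin S$, the quotient stays bounded. Conversely, suppose it is bounded along a sequence $r_j\to0$. Let $T$ be the current from Section 3, and take $z_0\in\spt T$ over $x_0$.

Since $G$ is dense in $\spt T$, the dilations of $T$ about $z_0$ by the factors $1/r_j$ have uniformly bounded supports over $B_1$. They subconverge to a tangent cone, which is therefore graphical. By Proposition \ref{p3}, this cone is a non-vertical plane of multiplicity one. By (F3), $z_0\in\Reg T$ and $\Jac(z_0)>0$. Hence $z_0\in G$ and $x_0\notin S$.
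\end{proof}

\end{document}
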